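\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\g}{\mathfrak g}
\newcommand{\h}{\mathfrak h}
\newcommand{\uu}{\mathfrak u}
\newcommand{\nn}{\mathfrak n}
\newcommand{\kk}{\mathfrak k}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}

\title[Quasihomogeneous closed Lorentz manifolds]{Quasihomogeneous closed Lorentz manifolds\\ are locally homogeneous}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Gromov proved that if the local isometries of a pseudo-Riemannian manifold have a dense orbit, then this orbit is open. We prove that on a closed smooth Lorentz manifold of any dimension it is the whole manifold. More generally, a closed Lorentz manifold whose locally homogeneous open subsets have dense union is locally homogeneous. The same holds for geodesically complete Lorentz manifolds of finite volume. Without a global hypothesis the statement fails in every dimension at least three, even for analytic metrics.
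\end{abstract}

\maketitle

\section{Introduction}

Manifolds are smooth, connected and without boundary. A pseudo-Riemannian manifold is \emph{locally homogeneous} if its pseudogroup of local isometries is transitive. Following \cite{Fr}, it is \emph{quasihomogeneous} if the union of its locally homogeneous open subsets is dense. These subsets may carry different geometries.

Gromov's open-dense orbit theorem \cite[3.3.A]{Gr} says that a dense orbit of the local isometries is open. Whether this orbit must be the whole manifold is a question going back to D'Ambra and Gromov \cite[7.3.C]{DG}; see also \cite[Question 1.2]{Fr}. We answer it for closed Lorentz manifolds.

\subsection*{Previous results}
To our knowledge, the best results for closed Lorentz manifolds are the following.
\begin{itemize}
\item Zeghib \cite{Ze} classified the non-equicontinuous isometric flows in dimension three. This covers three-manifolds with an isometric flow that has a dense orbit.
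\item Dumitrescu \cite{Du} proved that a closed \emph{analytic three-manifold} with a nonempty locally homogeneous open subset is locally homogeneous.
\item Melnick \cite{Me} proved, in any dimension, that an open dense locally homogeneous subset forces local homogeneity if the manifold is \emph{analytic, complete and aspherical} and the isometry group of its universal cover has \emph{semisimple} identity component.
\item Frances \cite[Theorems A and B]{Fr} proved that a closed smooth \emph{three-manifold} whose isometry group has a dense orbit is locally homogeneous. He obtained the same conclusion for any smooth Lorentz three-manifold whose local Killing algebra has dimension at least four on a dense open set. He remarks that a generalization to arbitrary dimension ``seems to be rather challenging''.
\end{itemize}
Dumitrescu and Melnick \cite[Question 1]{DM} ask whether a smooth Lorentz three-manifold that is locally homogeneous on a dense open set is locally homogeneous. The results above leave this open even for closed manifolds.

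\subsection*{New results}

\begin{theorem}\label{main}
Let $(M,g)$ be a smooth Lorentz manifold of any dimension. Assume that
\begin{enumerate}
\item[(i)] $M$ is compact, or
\item[(ii)] $M$ is geodesically complete and has finite volume.
\end{enumerate}
If $(M,g)$ is quasihomogeneous, then it is locally homogeneous.
\end{theorem}

No completeness is assumed in case (i).

\begin{corollary}\label{dense}
Assume \textup{(i)} or \textup{(ii)}. If the pseudogroup of local isometries has a dense orbit, then it is transitive. In particular, a closed Lorentz manifold whose isometry group has a dense orbit is locally homogeneous.
\end{corollary}

\begin{corollary}\label{analytic}
Assume \textup{(i)} or \textup{(ii)}. If $g$ is real-analytic and some nonempty open subset is locally homogeneous, then $M$ is locally homogeneous.
\end{corollary}

Thus the Dumitrescu--Melnick question has a positive answer for closed manifolds of every dimension. For arbitrary manifolds the answer is negative: Section \ref{example} gives an explicit analytic example. That example also contradicts the local statement \cite[Theorem 1]{DM}, which we do not use. We make no claim about other signatures.

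\subsection*{Method and credit}
Our starting point is the proof by Hanounah, Mehidi and Zeghib \cite{HMZ} that simply connected non-flat homogeneous plane waves are inextendible; see \cite{ABZ} for dimension three. In that proof, the leaves of a lightlike geodesic foliation are shown to be complete, and the foliation and the Killing algebra are extended to a hypothetical boundary. The boundary is then a leaf to which every Killing field is tangent. We also borrow from \cite{HMZ} the use of the action of the Killing algebra on the space of leaves.

We show that the same picture arises whenever a quasihomogeneous Lorentz manifold fails to be locally homogeneous. In this generality the Killing algebra is unknown, so we replace its classification by a determinant estimate. At the boundary, the tangency of the Killing fields makes a certain determinant tend to zero. The logarithmic differential of this determinant computes the divergence of invariant vector fields tangent to the leaves. We prove that the relevant fields are complete, so that their divergence vanishes by finiteness of volume. These facts are incompatible.

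Three further ideas come from the literature. The choice of a piece of maximal rank and the use of constant vector fields on the frame bundle follow Frances \cite{Fr}. The volume spanned by Killing fields and the closedness of unipotent orbits are used in dimension three in \cite{Du,DM}. The existence assertion in Lemma \ref{orbit}(a) is Hervik's alignment theorem \cite{He}.

\section{Preliminaries}

In dimension two, a quasihomogeneous metric has constant curvature, so Theorem \ref{main} is clear. Let $m=\dim M\ge3$. After passing to a finite cover, we assume that $M$ is oriented and time-oriented.

Put $E=\R^{1,m-1}$ and $G=SO_0(1,m-1)$. Let $\pi:\widehat M\to M$ be the $G$-bundle of oriented and time-oriented orthonormal frames $b:E\to T_xM$. Regard the curvature $R$ as a covariant tensor, and set
\[
\kappa_j(b)=(b^*R,\;b^*\nabla R,\;\dots,\;b^*\nabla^jR).
\]
This map takes values in a finite sum of spaces of tensors on $E$, and $\kappa_j(bh)=h^{-1}\kappa_j(b)$ for $h\in G$. Fix $k=\dim G+1$ and write $\kappa=\kappa_k$. We use the following standard facts.

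\begin{enumerate}
\item[(F1)] If $\kappa$ maps the frames over a connected open set into one $G$-orbit, then this set is locally homogeneous and its local Killing fields span every tangent space. This is Singer's theorem, extended to indefinite metrics by Podest\`a and Spiro; see \cite[Theorem 1 and Section 3]{Pe}. Conversely, over a connected locally homogeneous open set, every $\kappa_j$ takes values in one orbit.
\item[(F2)] A locally homogeneous metric is real-analytic in a suitable atlas. On a simply connected analytic pseudo-Riemannian manifold, every germ of a Killing field extends to a global analytic Killing field \cite{No,Am}.
\item[(F3)] A Killing field $K$ satisfies $\nabla_Z(\nabla K)=R(Z,K)$. Hence $(K,\nabla K)$ solves a linear differential equation along every curve, and its value at one point determines $K$.
\item[(F4)] Orbits of $G$ in a finite-dimensional representation are embedded submanifolds. Orbits of a connected unipotent linear group are closed (Kostant--Rosenlicht \cite{Ro}; see \cite{Bi} over $\R$).
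\item[(F5)] A finite-dimensional transitive Lie algebra of vector fields on an interval is isomorphic to $\R$, $\mathfrak{aff}(\R)$ or $\mathfrak{sl}_2(\R)$ (Lie; see \cite[Chapter 2]{Ol}).
\end{enumerate}

Let $\ell\subset E$ be a null line. Give a vector weight $1$ if it lies in $\ell$, weight $0$ if it lies in $\ell^\perp\setminus\ell$, and weight $-1$ otherwise. A covariant tensor is \emph{aligned with $\ell$} if it vanishes on every tuple of vectors of positive total weight. A list of tensors is aligned if each entry is. Aligned tensors form a linear subspace. Inserting a vector of $\ell^\perp$ into an aligned tensor gives an aligned tensor.

\begin{lemma}\label{orbit}
Let $W$ be a finite sum of spaces of covariant tensors on $E$. Suppose that the orbit of $w\in W$ is not closed.
\begin{enumerate}
\item[(a)] The element $w$ is aligned with exactly one null line $\R e$.
\item[(b)] The stabilizer of $w$ in $G$ fixes $e$.
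\item[(c)] If $h_j\in G$ and $h_jw$ converges to a point outside $Gw$, then $h_je\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
For distinct null lines $\ell,\ell'$, let $a_t$ act by $\exp(-t)$ on $\ell$, by $\exp(t)$ on $\ell'$, and trivially on $(\ell+\ell')^\perp$. Decompose $W=\bigoplus W_i$, where $a_t$ acts on $W_i$ by $\exp(-it)$. The elements aligned with $\ell$ form the subspace $\bigoplus_{i\ge0}W_i$.

Let $A=\{a_t\}$ and $A^+=\{a_t:t\ge0\}$, and let $N$ be the unipotent group of null rotations about $\ell$. For a suitable maximal compact subgroup $Q$ we have
\[
G=QA^+Q=QAN=QNA.
\]
No element $w'$ of $Gw$ is fixed by $A$. Otherwise $Gw=QNw'$ would be closed, by (F4).

(a) Choose $h_j$ with $h_jw$ converging to a point outside $Gw$. Write $h_j=k_ja_{t_j}l_j$ with $k_j,l_j\in Q$ and $t_j\ge0$. Then $t_j\to+\infty$, and we may assume $l_j\to l$. Since $a_{t_j}l_jw$ is bounded, the components of $lw$ with $i<0$ vanish. Thus $w$ is aligned with $l^{-1}\ell$. If $w$ were aligned with two null lines, it would be fixed by the corresponding group $A$, which is impossible.

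Now take $\ell=\R e$. Consider any sequence $h_j=k_ja_{t_j}n_j\in QAN$ for which $h_jw$ is bounded. We claim that $t_j$ is bounded below. Each $n_jw$ is aligned with $\ell$ and has the same component $w_0\in W_0$ as $w$. If $t_j\to-\infty$ along a subsequence, boundedness of $a_{t_j}n_jw$ forces $n_jw\to w_0$. Then $w_0\in Nw$ by (F4). But $w_0$ is fixed by $A$, a contradiction. This proves the claim. In particular, $h_je=\exp(-t_j)k_je$ is bounded.

(b) If $hw=w$, then $he=\lambda e$ with $\lambda>0$, by (a). The claim, applied to the positive and to the negative powers of $h$, gives $\lambda=1$.

(c) Suppose that $t_j$ has a bounded subsequence. Along a further subsequence, $k_j$ and $t_j$ converge, hence so does $n_jw$. Its limit lies in $Nw$, so the limit of $h_jw$ lies in $Gw$. This contradiction shows that $t_j\to+\infty$.
\end{proof}

\section{A null vector field that vanishes at the boundary}

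From now until the end of Section \ref{end}, $M$ satisfies the hypotheses of Theorem \ref{main}.

\begin{lemma}\label{piece}
There are a nonempty connected locally homogeneous open set $\Omega\subset M$ and a $G$-orbit $\OO$ such that $\kappa(b)\in\OO$ for every frame over $\Omega$, and $\kappa(b)\notin\OO$ for every frame over $\partial\Omega$.
\end{lemma}

\begin{proof}
By equivariance, $\dim G\kappa(b)\le\operatorname{rank}d_b\kappa$. Equality holds over locally homogeneous open sets. Let $r$ be the largest rank that occurs over such sets. Their union is dense, so $\operatorname{rank}d\kappa\le r$ everywhere.

The set $M_r$ of points over which $\dim G\kappa(b)=r$ is therefore open and nonempty, and $\kappa$ has constant rank $r$ over it. By the constant rank theorem, a small neighbourhood of such a frame $b$ is mapped onto an $r$-dimensional submanifold. The orbit $G\kappa(b)$ contains a neighbourhood of $\kappa(b)$ in that submanifold. Hence the preimage of each orbit is open in $\pi^{-1}(M_r)$.

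Let $\Omega$ be a component of $M_r$. Over $\Omega$, the map $\kappa$ takes values in one orbit $\OO$, so $\Omega$ is locally homogeneous by (F1). Points of $\partial\Omega$ lie outside $M_r$, and over them the orbits have dimension less than $r$.
\end{proof}

\emph{We assume that $\Omega\ne M$ and derive a contradiction.}

Since $\partial\Omega\neq\emptyset$, the orbit $\OO=Gw$ is not closed. Let $e$ be given by Lemma \ref{orbit}. Define a vector field $V$ on $\Omega$ by
\[
V(\pi b)=b(he)\qquad\text{whenever }\kappa(b)=hw.
\]
By Lemma \ref{orbit}(b), this is a well-defined smooth null vector field without zeros. By Lemma \ref{orbit}(c),
\begin{equation}\label{vanish}
V(x)\longrightarrow0\qquad\text{as }x\to p\in\partial\Omega .
\end{equation}
Put $\omega=g(V,\cdot)$. The bundle $S=V^\perp/\R V$ inherits a positive definite metric.

Call an object on $\Omega$ \emph{invariant} if the flows of all local Killing fields preserve it. The field $V$ is invariant. Invariant functions are constant, and invariant tensors are analytic in the atlas given by (F2).

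\begin{lemma}\label{kundt}
Every $\nabla^jR$ is aligned with $\R V$. There is an invariant linear form $\alpha$ on $V^\perp$ such that
\begin{equation}\label{alpha}
\nabla_XV=\alpha(X)V\qquad(X\in V^\perp).
\end{equation}
\end{lemma}

\begin{proof}
For $j\ge k$, the values of $\kappa_j$ over $\Omega$ form one orbit. Its closure contains the values over $\partial\Omega$, whose truncations to order $k$ are not in $\OO$. So this orbit is not closed. By Lemma \ref{orbit}(a), $\kappa_j(b)$ is aligned with a null line. This must be the unique line with which $\kappa(b)$ is aligned, which proves the first assertion.

Let $X\in V_x^\perp$, and let $b(t)$ be a parallel frame along the geodesic with initial velocity $X$. The derivatives of $\kappa(b(t))$ at $t=0$ are obtained by inserting copies of $X$ into the tensors $\nabla^jR$. They are all aligned with the line $\ell=b(0)^{-1}(\R V_x)$. By analyticity, $\kappa(b(t))$ is aligned with $\ell$ for small $t$. By uniqueness, $V$ spans $b(t)\ell$ along the geodesic. This gives \eqref{alpha}.
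\end{proof}

We record some consequences. By \eqref{alpha}, $\nabla_XY\in V^\perp$ for all sections $X,Y$ of $V^\perp$. So $V^\perp$ is tangent to a foliation of $\Omega$ with totally geodesic leaves. Alignment of $R$ gives
\begin{equation}\label{curv}
R(V,X)V=0,\qquad R(V,X)Y\in\R V\qquad(X,Y\in V^\perp).
\end{equation}
On each leaf, $\alpha$ is a one-form and $R(X,Y)V=d\alpha(X,Y)V$. Hence
\begin{equation}\label{dalpha}
d\alpha(V,X)=0\qquad(X\in V^\perp).
\end{equation}
By \eqref{alpha}, $\mathcal L_Vg$ vanishes on $V^\perp\times V^\perp$. So there is a unique one-form $\sigma$ on $\Omega$, necessarily invariant, with
\begin{equation}\label{sigma}
\mathcal L_Vg=\sigma\otimes\omega+\omega\otimes\sigma .
\end{equation}
Finally, $\nabla V$ takes values in $V^\perp$ and maps $V^\perp$ into $\R V$. Thus $\Div V=\alpha(V)$, and there is an invariant section $\tau$ of $S$ with
\begin{equation}\label{tau}
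\nabla_ZV\equiv\omega(Z)\,\tau\pmod{\R V}\qquad(Z\in T\Omega).
\end{equation}

\section{Completeness along the leaves}

This is the only section that uses hypothesis (i) or (ii).

\begin{lemma}\label{complete}
\begin{enumerate}
\item[(a)] The field $V$ is complete on $\Omega$, and $\alpha(V)=\Div V=0$.
\item[(b)] A geodesic of $M$ that is tangent to $V^\perp$ at a point of $\Omega$ stays in $\Omega$.
\item[(c)] Let $X$ be an invariant vector field on $\Omega$ with $X\perp V$ and $[X,V]\in\R V$. Then $X$ is complete and $\Div X=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
An invariant vector field has constant divergence. If it is complete on $\Omega$, this constant is zero, because $0<\vol(\Omega)<\infty$.

Measure lengths with an auxiliary complete Riemannian metric on $M$. We use the following observation.

\smallskip
\noindent$(*)$ \emph{A curve $x:[0,t_0)\to\Omega$ that is tangent to $V^\perp$, has finite length, and satisfies $\int|\alpha(x')|\,dt<\infty$ converges to a point of $\Omega$.}
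\smallskip

Indeed, the curve converges in $M$. The nonzero field $\exp\bigl(-\int_0^t\alpha(x')\bigr)V$ is parallel along it. By Gronwall's inequality, the norm of this field is bounded below. So $V$ does not tend to zero, and by \eqref{vanish} the limit is not in $\partial\Omega$.

(a) The function $\alpha(V)$ is constant. An integral curve of $V$ defined on a bounded time interval has finite length. In case (i), this holds because $V$ is bounded, by \eqref{vanish}. In case (ii), it holds because the curve is a reparametrized geodesic whose affine parameter $\int\exp(\alpha(V)t)\,dt$ is bounded. By $(*)$, $V$ is complete, and (a) follows.

(b) Since $\alpha(V)=0$, the form $\alpha$ descends to $S$, where it has constant norm. So $|\alpha(Y)|\le C\,g(Y,Y)^{1/2}$ for $Y\in V^\perp$. The integral condition in $(*)$ is therefore automatic for curves of finite length. A geodesic as in (b) remains in its leaf as long as it remains in $\Omega$, so by $(*)$ it cannot reach $\partial\Omega$.

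(c) \emph{Case \textup{(i)}.} The field $X$ need not be bounded, so we first correct it in the direction of $V$. Choose a timelike vector field $T$ on $M$ and put
\[
B=X+aV,\qquad a=-g(X,T)/g(V,T).
\]
Then $B\in T^\perp$, and $g(B,B)=g(X,X)$ is constant. Since $M$ is compact and $g$ is positive definite on $T^\perp$, the field $B$ is bounded. It is tangent to $V^\perp$, so it is complete on $\Omega$ by $(*)$.

Write $[X,V]=\lambda V$. By invariance $\lambda$ is constant, so the flow $\Phi^t$ of $V$ satisfies $\Phi^t_*X=X+\lambda tV$. Let $y:\R\to\Omega$ be an integral curve of $B$, and let $\psi:\R\to\R$ solve the linear equation
\[
\psi'+\lambda\psi+a(y(t))=0,\qquad\psi(0)=0.
\]
The curve $t\mapsto\Phi^{\psi(t)}(y(t))$ is defined for all $t$, by (a). Its velocity is
\[
X+\bigl(\psi'+\lambda\psi+a(y(t))\bigr)V=X.
\]
So $X$ is complete.

\emph{Case \textup{(ii)}.} By (b), for each $x\in\Omega$ the map $\exp_x:V_x^\perp\to\Omega$ is everywhere defined and analytic. Fix $o\in\Omega$. For some $\varepsilon>0$, the integral curve of $X$ through $o$ has the form $\exp_oZ(t)$ for $|t|<\varepsilon$, where $Z$ is an analytic curve in $V_o^\perp$. Given $x\in\Omega$, choose a germ of isometry $\varphi$ that sends $o$ to $x$ and preserves $X$ and $V$. The analytic curve $\exp_x(d\varphi\,Z(t))$ is an integral curve of $X$ for small $t$, hence for all $|t|<\varepsilon$. Since $\varepsilon$ does not depend on $x$, the field $X$ is complete.
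\end{proof}

\section{A formula for the divergence}

Let $\g$ be the Killing algebra of the universal cover $\widetilde\Omega$. We use the same letters for tensors on $\Omega$ and for their lifts. Write
\[
(Y\wedge V)(Z)=g(V,Z)\,Y-g(Y,Z)\,V.
\]

For $x\in\widetilde\Omega$, let $\h_x=\{K\in\g:K(x)=0\}$. If $K\in\h_x$, then $\nabla_VK=\nabla_KV=0$ at $x$. So the skew-symmetric endomorphism $(\nabla K)_x$ induces an element $\rho_x(K)\in\mathfrak{so}(S_x)$. Let $\uu_x\subset\h_x$ be the kernel of $\rho_x$. Its elements are null rotations: for $K\in\uu_x$ there is a unique $Y_x(K)\in S_x$ with
\[
(\nabla K)_x=Y_x(K)\wedge V.
\]
The number
\[
q=\dim\uu_x
\]
does not depend on $x$. We have three injective linear maps
\begin{equation}\label{three}
Y_x:\uu_x\to S_x,\qquad \rho_x:\h_x/\uu_x\to\mathfrak{so}(S_x),\qquad \mathrm{ev}_x:\g/\h_x\xrightarrow{\ \sim\ }T_x\widetilde\Omega .
\end{equation}
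The first two targets are Euclidean spaces, where $|\rho|^2=-\tr\rho^2$ on $\mathfrak{so}(S_x)$. The third carries the Lorentzian volume density. Hence each of the three sources carries a density, and their product is a density on $\g$, canonically attached to $x$.

Fix a Euclidean inner product on $\g$. The canonical density at $x$ is $\Delta(x)$ times the Euclidean one, where
\[
\Delta=\Delta_1\Delta_2\Delta_3>0.
\]
Here $\Delta_1,\Delta_2,\Delta_3$ are the absolute Jacobians of the maps \eqref{three} onto their images, for the Euclidean structures induced from $\g$ on the sources. A map from the zero space has Jacobian $1$.

\begin{lemma}\label{div}
The form $\mu=d\log\Delta$ descends to a closed invariant one-form on $\Omega$. Every invariant vector field $X\perp V$ satisfies
\begin{equation}\label{divformula}
\Div X=\mu(X)+q\,\alpha(X).
\end{equation}
\end{lemma}

\begin{proof}
Let $\varphi$ be an isometry between connected open subsets of $\widetilde\Omega$ that preserves $V$. By (F2), it induces an automorphism $\varphi_*$ of $\g$. This automorphism carries the canonical density at $x$ to the one at $\varphi(x)$. Thus
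\[
\Delta(\varphi(x))\,|\det\varphi_*|=\Delta(x),
\]
and $\varphi$ preserves $\mu$. This applies to deck transformations and to flows of Killing fields, and proves the first assertion.

Let $x(t)$ be an integral curve of $X$. Since $X$ commutes with $\g$, the subspace $\h_{x(t)}\subset\g$ does not depend on $t$. Let $K_1,\dots,K_m$ be an orthonormal basis of its orthogonal complement. Along the curve, $\Delta_3=|\vol(K_1,\dots,K_m)|$. Since $[X,K_i]=0$, we get
\[
X\log\Delta_3=\Div X.
\]

For $K\in\h_{x(0)}$, the tensor $\nabla K$ is parallel along the curve, by (F3). By \eqref{alpha}, the parallel translate of $V_{x(0)}$ is $\exp(-t\alpha(X))V_{x(t)}$. Parallel transport therefore induces isometries between the spaces $S_{x(t)}$. It follows that $|\rho_{x(t)}(K)|$ is constant, so $\uu_{x(t)}$ and $\Delta_2$ are constant along the curve. For $K\in\uu_{x(0)}$ it also follows that
\[
|Y_{x(t)}(K)|=\exp(-t\alpha(X))\,|Y_{x(0)}(K)|.
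\]
So $X\log\Delta_1=-q\,\alpha(X)$. Adding the three derivatives gives \eqref{divformula}.
\end{proof}

\section{Killing fields at the boundary}

Any two points of $M$ are joined by a broken timelike geodesic, whose segments may have either time orientation. Since $\Omega\ne M$, there is thus a unit timelike geodesic $c:[0,s_0]\to M$ with
\[
c(0)=p\in\partial\Omega,\qquad c((0,s_0])\subset\Omega.
\]
Lift $c|_{(0,s_0]}$ to $\widetilde\Omega$, and keep the same name for the lift. Identify the tangent spaces along $c$ by parallel transport. In this section, $C$ denotes constants independent of $s$.

The linear equation (F3) has smooth coefficients on the closed interval $[0,s_0]$. So, for $K\in\g$, the pair $(K(s),\nabla K(s))$ of values along $c$ extends smoothly to $s=0$. Moreover,
\begin{equation}\label{inj}
K\longmapsto(K(0),\nabla K(0))\quad\text{is injective on }\g.
\end{equation}

Since $c'$ is timelike, the function
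\[
f(s)=\omega(c'(s))
\]
has no zeros on $(0,s_0]$. Replacing $V$ by $-V$ if necessary, we assume $f>0$. By \eqref{vanish} and \eqref{sigma},
\begin{equation}\label{f}
\lim_{s\to0}f(s)=0,\qquad(\log f)'=\sigma(c').
\end{equation}
Put $L(s)=V(c(s))/f(s)$. This is a null vector with $g(L,c')=1$. Its derivative $L'$ lies in the Euclidean space $(c')^\perp$. By \eqref{tau}, $g(L',L')=|\tau|^2$, which is constant. Hence $L$ is Lipschitz, and it has a nonzero null limit $L(0)$.

The next lemma is the analogue of the tangency to the boundary leaf in \cite{HMZ}.

\begin{lemma}\label{tangent}
For every $K\in\g$ we have $K(0)\in L(0)^\perp$. Consequently
\begin{equation}\label{omegaK}
|\omega(K)(c(s))|\le C\,s\,f(s).
\end{equation}
\end{lemma}

\begin{proof}
The solder form and the Levi-Civita connection form together define a parallelism $\varpi$ of $\widehat M$. Let $b(s)$ be a parallel frame along $c$, and let $\widehat K$ be the natural lift of $K$ to the frame bundle. The vector $\xi(s)=\varpi(\widehat K(b(s)))$ is given by the components of $(K(s),\nabla K(s))$. So it extends continuously to $s=0$.

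Let $\eta_s(t)$ be the integral curve of the vector field $\varpi^{-1}(\xi(s))$ that starts at $b(s)$. For some $\varepsilon>0$, it is defined for all $|t|\le\varepsilon$ and $s\in[0,s_0]$, and it depends continuously on $s$.

Let $s>0$. The flow of $\widehat K$ preserves $\varpi$, so $\varpi(\widehat K)$ is constant along its orbits. Thus, for small $t$, the curve $\eta_s$ is an orbit of $\widehat K$, and $\kappa\circ\eta_s$ is constant. By analyticity, $\kappa\circ\eta_s$ stays constant as long as $\eta_s$ stays over $\Omega$. Its value lies in $\OO$, so $\eta_s$ cannot reach a frame over $\partial\Omega$. Hence $\kappa\circ\eta_s$ is constant on $[-\varepsilon,\varepsilon]$.

Letting $s\to0$, we obtain $\kappa(\eta_0(t))=\kappa(b(0))\notin\OO$. So the curve $\pi\circ\eta_0$ avoids $\Omega$. It passes through $p$ with velocity $K(0)$.

Now let $F_s$ be the image under $\exp_{c(s)}$ of a ball of small fixed radius in $L(s)^\perp$. As $s\to0$, these hypersurfaces converge to $F_0$ in the $C^1$ topology. By Lemma \ref{complete}(b), $F_s\subset\Omega$ for $s>0$. If $K(0)$ were transverse to $T_pF_0=L(0)^\perp$, the curve $\pi\circ\eta_0$ would meet $F_s$ for small $s>0$. This is impossible, so $K(0)\in L(0)^\perp$.

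Finally, $g(K(s),L(s))$ is Lipschitz and vanishes at $s=0$. This gives \eqref{omegaK}.
\end{proof}

\begin{lemma}\label{det}
We have $\Delta(c(s))\,f(s)^q\to0$ as $s\to0$.
\end{lemma}

\begin{proof}
The pairs $(K(s),\nabla K(s))$ are uniformly bounded for unit vectors $K\in\g$. Let $K$ be such a vector and let $x=c(s)$. If $K\in\uu_x$, then
\[
f(s)^2\,|Y_x(K)|^2=g(\nabla_{c'}K,\nabla_{c'}K)\le C.
\]
If $K\in\h_x$, then
\[
|\rho_x(K)|^2=-\tr\bigl((\nabla K)_x^2\bigr)\le C.
\]
Hence $\Delta_1f^q$ and $\Delta_2$ are bounded along $c$.

The factor $\Delta_3(c(s))$ is at most the norm of the alternating form
\[
(K_1,\dots,K_m)\longmapsto\vol(K_1(s),\dots,K_m(s))
\]
on $\g$. This form depends continuously on $s\in[0,s_0]$. It vanishes at $s=0$, because all the vectors $K(0)$ lie in one hyperplane, by Lemma \ref{tangent}.
\end{proof}

When $q>0$, we need to extend the term $q\alpha$ in \eqref{divformula} to directions transverse to the leaves. For this we show that $\g$ acts on the local space of leaves through a solvable algebra.

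\begin{lemma}\label{affine}
Suppose $q>0$. There is $K_*\in\g$ such that $\omega(K_*)$ has no zeros and
\[
\beta=d\log|\omega(K_*)|
\]
descends to an invariant one-form on $\Omega$. The form $\frac12(\sigma+\beta)$ restricts to $\alpha$ on $V^\perp$.
\end{lemma}

\begin{proof}
We first note that, for any $K\in\g$,
\begin{equation}\label{closed}
\theta=\omega/\omega(K)\quad\text{is closed wherever }\omega(K)\ne0.
\end{equation}
Indeed, $d\theta$ vanishes on $V^\perp\times V^\perp$ by integrability. Also $\iota_Kd\theta=0$, because $\mathcal L_K\theta=0$ and $\theta(K)=1$.

The algebra $\g$ acts transitively on the local space of leaves. By analyticity, the kernel of this action is the ideal $\kk=\{K:\omega(K)\equiv0\}$. By (F5), $\g/\kk$ is isomorphic to $\R$, $\mathfrak{aff}(\R)$ or $\mathfrak{sl}_2(\R)$.

\smallskip
\emph{Step 1: null rotations are tangent to $V$ along their leaf.}
For $x\in\widetilde\Omega$, let $\nn_x$ be the space of all $K\in\g$ that take values in $\R V$ along the leaf through $x$. By analyticity, it suffices to check this condition near $x$ in the leaf. We claim that $\uu_x\subset\nn_x$.

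Let $K\in\uu_x$, and let $\gamma$ be a geodesic of the leaf starting at $x$. Along $\gamma$, the field $K$ is a Jacobi field with initial value $0$ and initial derivative in $\R V$. The line $\R V$ is parallel along $\gamma$, and by \eqref{curv} it is preserved by $R(\cdot,\gamma')\gamma'$. So $K$ stays in $\R V$ along $\gamma$. This proves the claim.

\smallskip
\emph{Step 2: $\g/\kk$ is not $\mathfrak{sl}_2(\R)$.}
Suppose that it is. By the Levi decomposition, it lifts to a subalgebra of $\g$. Let $J$ be the element of this subalgebra corresponding to $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. Finite-dimensional representations of $\mathfrak{sl}_2(\R)$ integrate to $SL_2(\R)$, so
\[
\exp(2\pi\ad J)=\mathrm{id}_\g.
\]
The stabilizer of a leaf in $\g/\kk$ is a two-dimensional subalgebra, so it contains no nonzero elliptic element. Thus $\omega(J)$ has no zeros. By \eqref{closed}, $\omega/\omega(J)=dD$ for a function $D$ on $\widetilde\Omega$. By \eqref{omegaK},
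\[
\Bigl|\frac{d}{ds}D(c(s))\Bigr|=\frac{f(s)}{|\omega(J)(c(s))|}\ge\frac1{Cs}.
\]
So $D(c(s))$ is monotone and unbounded as $s\to0$. Choose $s_j\to0$ with $D(c(s_j))\in2\pi\mathbb Z$.

The local flow $\varphi^t$ of $J$ satisfies
\[
D(\varphi^tx)=D(x)+t,\qquad \nn_{\varphi^tx}=\exp(-t\ad J)\,\nn_x.
\]
Hence the subspace $\exp(D(x)\ad J)\,\nn_x$ is constant along this flow. It is also constant along the leaves, so it is constant on $\widetilde\Omega$. Therefore $\nn=\nn_{c(s_j)}$ does not depend on $j$.

Since $q>0$, we can choose unit vectors $K_j\in\uu_{c(s_j)}$. They lie in $\nn$ by Step 1. After passing to a subsequence, they converge to a unit vector $K\in\nn$. We have
\[
K_j(s_j)=0,\qquad\nabla K_j(s_j)=Y_j\wedge L(s_j),
\]
where $Y_j$ can be chosen orthogonal to both $L(s_j)$ and $c'(s_j)$. With this choice, $Y_j=\nabla_{c'}K_j(s_j)$. Passing to the limit gives
\[
K(0)=0,\qquad\nabla K(0)=Y\wedge L(0),\qquad Y=\nabla_{c'}K(0)\perp c'(0).
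\]
By \eqref{inj}, $Y\ne0$, so $g(Y,Y)>0$. Hence
\[
g(K(s),K(s))=s^2g(Y,Y)+O(s^3)>0
\]
for small $s>0$. But $K\in\nn$, so $K(s_j)$ is a multiple of the null vector $V$ for every $j$. This is a contradiction.

\smallskip
\emph{Step 3: construction of $\beta$.}
Both $\R$ and $\mathfrak{aff}(\R)$ have a unique one-dimensional ideal. Let $K_*\in\g$ project to a generator of this ideal of $\g/\kk$. There is a linear form $\chi$ on $\g$ with $[K,K_*]\equiv\chi(K)K_*$ modulo $\kk$. Thus
\[
K\bigl(\omega(K_*)\bigr)=\omega([K,K_*])=\chi(K)\,\omega(K_*)\qquad(K\in\g).
\]
So the flows of Killing fields multiply $\omega(K_*)$ by nonzero constants. This function is not identically zero, hence has no zeros, and $\beta$ is invariant. Deck transformations preserve $\kk$ and the one-dimensional ideal of $\g/\kk$. So they also multiply $\omega(K_*)$ by constants, and $\beta$ descends to $\Omega$.

By \eqref{closed}, $d\omega=\beta\wedge\omega$. For $X\in V^\perp$ and any $Z$, equations \eqref{alpha} and \eqref{sigma} now give
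\[
2\alpha(X)\,\omega(Z)=2(\nabla_X\omega)(Z)=(\mathcal L_Vg)(X,Z)+d\omega(X,Z)=(\sigma+\beta)(X)\,\omega(Z).
\]
This proves the last assertion.
\end{proof}

\section{End of the proofs}\label{end}

\begin{proof}[Proof of Theorem \ref{main}]
Define an invariant one-form $\delta$ on $\Omega$ and a positive function $P$ on $(0,s_0]$ by
\[
\begin{aligned}
\delta&=\mu, & P(s)&=\Delta(c(s)) &&\text{if }q=0,\\
\delta&=\mu+\tfrac q2(\sigma+\beta),\quad & P(s)&=\Delta(c(s))\bigl(f(s)\,|\omega(K_*)(c(s))|\bigr)^{q/2}\quad &&\text{if }q>0.
\end{aligned}
\]
By \eqref{f},
\begin{equation}\label{logP}
(\log P)'=\delta(c').
\end{equation}
By \eqref{omegaK} and Lemma \ref{det},
\begin{equation}\label{Pzero}
P(s)\le C\,\Delta(c(s))\,f(s)^q\longrightarrow0\qquad\text{as }s\to0.
\end{equation}

In both cases $\delta$ restricts to $\mu+q\alpha$ on $V^\perp$. By Lemma \ref{div},
\begin{equation}\label{deltadiv}
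\delta(Z)=\Div Z\qquad\text{for every invariant vector field }Z\perp V.
\end{equation}
In particular $\delta(V)=0$, by Lemma \ref{complete}(a).

Let $X$ be the invariant vector field with $g(X,\cdot)=\delta$. Then $X\perp V$. For $Y\in V^\perp$ we have $(\mathcal L_Vg)(X,Y)=0$ by \eqref{sigma}. Using $\delta(V)=0$, $d\mu=0$ and \eqref{dalpha}, we obtain
\[
g([V,X],Y)=(\mathcal L_V\delta)(Y)=d\delta(V,Y)=q\,d\alpha(V,Y)=0.
\]
Hence $[X,V]\in\R V$. Lemma \ref{complete}(c) and \eqref{deltadiv} now give
\[
g(X,X)=\delta(X)=\Div X=0.
\]
A vector of $V^\perp$ with zero norm is a multiple of $V$. So $X=\lambda V$, where $\lambda$ is constant by invariance, and $\delta=\lambda\omega$.

By \eqref{logP}, $(\log P)'=\lambda f$, which is bounded on $(0,s_0]$. So $\log P$ is bounded, contradicting \eqref{Pzero}. Therefore $\Omega=M$, and $M$ is locally homogeneous.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dense}]
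By Gromov's theorem (\cite[3.3.A]{Gr}; see also \cite{Pe}), a dense open subset of $M$ is locally homogeneous. Apply Theorem \ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{analytic}]
By (F1) and (F2), the universal cover of $M$ has Killing fields $K_1,\dots,K_m$ that are linearly independent at some point. By analyticity they are independent on a dense open set. So $M$ is quasihomogeneous, and Theorem \ref{main} applies.
\end{proof}

\section{A global hypothesis is necessary}\label{example}

The metric below is a Schr\"odinger spacetime of dynamical exponent $5/2$, continued across its horizon. Such continuations appear, in other coordinates, in the work of Blau, Hartong and Rollier \cite[(3.31)]{BHR}. We point out what they imply for the present problem.

\begin{proposition}
In every dimension $m\ge3$ there is a real-analytic Lorentz manifold that is locally homogeneous on a dense open set but is not locally homogeneous.
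\end{proposition}

\begin{proof}
On $\{(u,v,y)\in\R^3:y>0\}$, consider the Lorentz metric
\[
g=\frac{2\,du\,dv+dy^2}{y^2}+\frac{u}{y^5}\,du^2.
\]
Each of its two summands is preserved by the vector fields
\[
K_1=\partial_v,\qquad K_2=5u\,\partial_u+v\,\partial_v+3y\,\partial_y,\qquad K_3=u^2\partial_u-\tfrac12y^2\partial_v+uy\,\partial_y.
\]
For $K_1$ and $K_2$ this is immediate. For $K_3$ it follows from
\begin{gather*}
\mathcal L_{K_3}(2\,du\,dv+dy^2)=2u\,(2\,du\,dv+dy^2),\qquad K_3(y^{-2})=-2uy^{-2},\\
\mathcal L_{K_3}(uy^{-5}du^2)=(1-5+4)\,u^2y^{-5}du^2=0.
\end{gather*}
The determinant of the three fields is $\pm2u^2y$. So each of the regions $u>0$ and $u<0$ is locally homogeneous, and $g$ is quasihomogeneous.

For a metric $y^{-2}(2\,du\,dv+dy^2+H(u,y)\,du^2)$, the conformal change formula for the Ricci tensor gives
\[
\mathrm{Ric}+2g=-\tfrac12\bigl(H_{yy}-H_y/y\bigr)\,du^2.
\]
Here $H=uy^{-3}$, so $\mathrm{Ric}+2g=-\frac{15}2\,uy^{-5}du^2$. The Ricci endomorphism is therefore diagonalizable exactly where $u=0$, and $g$ is not locally homogeneous.

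To make the two regions isometric to each other, replace $uy^{-5}du^2$ by $u^2y^{-6}du^2$, and replace $K_2$ by $3u\,\partial_u+v\,\partial_v+2y\,\partial_y$. The same computations apply: the determinant is now $\pm u^2y$, and $\mathrm{Ric}+2g=-12\,u^2y^{-6}du^2$. The isometry $(u,v,y)\mapsto(-u,-v,y)$ exchanges the two regions. So $\{u\ne0\}$ is a single open dense orbit of the local isometries.

For $m>3$, take the product with Euclidean $\R^{m-3}$.
\end{proof}

Theorem 1 of \cite{DM} asserts that no such analytic metric exists in dimension three. The examples show that this assertion needs an additional hypothesis. By Corollary \ref{analytic}, compactness is sufficient, in every dimension.

\begin{thebibliography}{99}

\bibitem{ABZ} S. Allout, A. Belkacem and A. Zeghib, \emph{On homogeneous 3-dimensional spacetimes: focus on plane waves}, arXiv:2210.11439.

\bibitem{Am} A. M. Amores, \emph{Vector fields of a finite type $G$-structure}, J. Differential Geom. 14 (1979).

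\bibitem{Bi} D. Birkes, \emph{Orbits of linear algebraic groups}, Ann. of Math. 93 (1971).

\bibitem{BHR} M. Blau, J. Hartong and B. Rollier, \emph{Geometry of Schr\"odinger space-times, global coordinates, and harmonic trapping}, arXiv:0904.3304.

\bibitem{DG} G. D'Ambra and M. Gromov, \emph{Lectures on transformation groups: geometry and dynamics}, Surveys in Differential Geometry 1 (1991).

\bibitem{Du} S. Dumitrescu, \emph{Dynamique du pseudo-groupe des isom\'etries locales sur une vari\'et\'e lorentzienne analytique de dimension 3}, Ergodic Theory Dynam. Systems 28 (2008); arXiv:math/0605434.

\bibitem{DM} S. Dumitrescu and K. Melnick, \emph{Quasihomogeneous three-dimensional real analytic Lorentz metrics do not exist}, arXiv:1406.2302.

\bibitem{Fr} C. Frances, \emph{Variations on Gromov's open-dense orbit theorem}, Bull. Soc. Math. France 146 (2018), 713--744; arXiv:1605.05755.

\bibitem{Gr} M. Gromov, \emph{Rigid transformations groups}, in G\'eom\'etrie diff\'erentielle (Paris, 1986), Travaux en Cours 33, Hermann, 1988, 65--139.

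\bibitem{HMZ} M. Hanounah, L. Mehidi and A. Zeghib, \emph{On homogeneous plane waves}, arXiv preprint, November 2023.

\bibitem{He} S. Hervik, \emph{A spacetime not characterised by its invariants is of aligned type II}, arXiv:1109.2551.

\bibitem{Me} K. Melnick, \emph{Compact Lorentz manifolds with local symmetry}, J. Differential Geom. 81 (2009); arXiv:math/0610629.

\bibitem{No} K. Nomizu, \emph{On local and global existence of Killing vector fields}, Ann. of Math. 72 (1960), 105--120.

\bibitem{Ol} P. J. Olver, \emph{Equivalence, Invariants, and Symmetry}, Cambridge University Press, 1995.

\bibitem{Pe} V. Pecastaing, \emph{On two theorems about local automorphisms of geometric structures}, arXiv:1402.5048.

\bibitem{Ro} M. Rosenlicht, \emph{On quotient varieties and the affine embedding of certain homogeneous spaces}, Trans. Amer. Math. Soc. 101 (1961).

\bibitem{Ze} A. Zeghib, \emph{Killing fields in compact Lorentz 3-manifolds}, J. Differential Geom. 43 (1996), 859--894.

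\end{thebibliography}

\end{document}
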